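\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nuclear Associated Spaces and Pe{\l}czy\'nski's Problem]{Nuclear Associated Spaces and Pe{\l}czy\'nski's Basis Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nuclear Fr\'echet space with a basis which is the direct sum of two closed subspaces without bases. In particular, a space may have a Schauder frame with a nuclear associated space and yet have no basis. This gives a negative answer, over both the real and the complex field, to a problem posed by Pe{\l}czy\'nski in 1970. The example can be taken to be a subspace, or a quotient, of the space of rapidly decreasing sequences. The obstruction to a basis is a Chern class.
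\end{abstract}

\maketitle

\section{Introduction}

Every frame for a Hilbert space is the image of a Riesz basis of a larger Hilbert space under a projection. Schauder frames carry this picture over to other spaces. If $X$ is a Banach or Fr\'echet space, then a sequence $(x_j,f_j)_{j=1}^\infty$ in $X\times X^*$ is a \emph{Schauder frame} for $X$ when
\begin{equation}
 x=\sum_{j=1}^\infty f_j(x)x_j\hspace{1cm}\textrm{ for all }x\in X.
\end{equation}
See \cite{CDOSZ} for Banach spaces and \cite{BFGR} for Fr\'echet spaces. A space $Z$ with a basis $(z_j)$ is an \emph{associated space} for the frame if the analysis operator $x\mapsto\sum f_j(x)z_j$ and the synthesis operator $\sum a_jz_j\mapsto\sum a_jx_j$ are well defined and continuous. In that case $X$ is isomorphic to a complemented subspace of $Z$. Conversely, projecting a basis of $Z$ onto a complemented subspace gives a Schauder frame with associated space $Z$.

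Pe{\l}czy\'nski \cite{P71} and Johnson, Rosenthal, and Zippin \cite{JRZ} proved that the complemented subspaces of Banach spaces with bases are exactly the separable spaces with the bounded approximation property. One may hope to choose the associated space to be as well behaved as the frame. For instance, a shrinking frame has a shrinking associated basis \cite{BFL}, and Beanland and Freeman \cite{BF} constructed such a basis explicitly. There is also a question in the opposite direction. How well behaved must the associated space be before $X$ is forced to have a basis of its own? Szarek's example \cite{Sz} shows that some hypothesis is needed.

Nuclearity is a natural candidate, since every basis of a nuclear Fr\'echet space is absolute \cite{DyM}. In 1970, Pe{\l}czy\'nski \cite{P70} asked the following question.
\begin{quote}
\emph{Does every complemented subspace of a nuclear Fr\'echet space with a basis have a basis?}
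\end{quote}
The answer is positive for power series spaces of finite type, by Mityagin and Henkin \cite{MH}, and for tame power series spaces of infinite type, by Dubinsky and Vogt \cite{DV}. Dronov and Kaplitskii \cite{DK} gave a positive answer for nuclear K\"othe spaces of class $(d_1)$ with a regular matrix. These include the space $s$ of rapidly decreasing sequences. In the negative direction, Mityagin and Zobin \cite{MZ} found nuclear Fr\'echet spaces without bases; see also \cite{DM}. Their argument excludes absolutely convergent frames along with bases, so it does not apply to complemented subspaces of nuclear spaces with bases. Taskinen \cite{Ta} gave a counterexample when ``nuclear'' is weakened to ``Schwartz''. To our knowledge the problem itself has remained open. We answer it in the following theorem.

\begin{theorem}\label{T:intro}
Over both $\R$ and $\C$, there is a nuclear Fr\'echet space $K$ with a basis and a decomposition $K=F\oplus G$ into closed subspaces such that neither $F$ nor $G$ has a basis. No finite power of $F$ or of $G$ has a basis. Furthermore, $K$ may be chosen isomorphic to a subspace of $s$, and it may instead be chosen isomorphic to a quotient of $s$.
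\end{theorem}

The last two properties cannot be combined. A space which is both a subspace and a quotient of $s$ is complemented in $s$ \cite{VW}, and then \cite{DK} applies to all of its complemented subspaces.

Theorem \ref{T:intro} comes from a general construction. Let $\F$ be the scalar field and let $\T^d=\R^d/2\pi\Z^d$. By a \emph{symbol} we mean a real analytic function
\[
 P(\theta)=\sum_{u\in\Z^d}e^{iu\cdot\theta}p_u\hspace{1cm}(\theta\in\T^d),
\]
where each $p_u$ is a $\nu\times\nu$ matrix over $\F$ and $P(\theta)^2=P(\theta)$ for all $\theta$. The ranges $P(\theta)\C^\nu$ form a complex vector bundle $V_P$ over $\T^d$. In Section \ref{S:construct} we define two nuclear K\"othe spaces which depend only on $d$ and $\nu$. Every symbol $P$ acts on each of them by convolution as a continuous projection $\Pi_P$.

\begin{theorem}\label{T:main}
Let $P$ be a symbol and let $K$ be either of the spaces in Definition \ref{D:K}. If $\Pi_P(K)$ has a basis, then for some $h\geqslant1$ the direct sum of $h$ copies of $V_P$ is a trivial bundle.
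\end{theorem}

Two ideas in the proof come from earlier work. The first is the scheme of \cite{MZ,DM}, in which a few norms on each finite dimensional block are repeated over arbitrarily long ranges of indices. The second comes from solid state physics, where a Chern class is known to obstruct the existence of exponentially localized Wannier bases \cite{Th,BPCMM}, although localized frames still exist \cite{Ku}. Non-periodic versions of this obstruction appear in \cite{LT,MMP}, and the device of twisting a finite system by a parameter $\theta$ goes back to \cite{NTW}. Our task is to obtain such localization from an arbitrary basis of a Fr\'echet space. The basis need not respect the blocks, it has no symmetry or orthogonality, and its constants on a block may be exponentially large.

Section \ref{S:prelim} contains the background and the symbol used for Theorem \ref{T:intro}. The spaces are built in Section \ref{S:construct}. In Section \ref{S:local} we show that a basis of $\Pi_P(K)$ gives an approximate localized basis for infinitely many blocks. In the final section we turn this into a trivialization of a bundle.

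\section{Nuclear K\"othe spaces and symbols}\label{S:prelim}

Let $\Omega$ be a countable set and let $0<w_1\leqslant w_2\leqslant\cdots$ be functions on $\Omega$. The corresponding \emph{K\"othe space} is the Fr\'echet space
\[
 K=\Big\{v\in\F^\Omega:\ \|v\|_k=\sum_{\omega\in\Omega}w_k(\omega)|v(\omega)|<\infty\textrm{ for all }k\in\N\Big\}.
\]
The unit vectors $(\delta_\omega)_{\omega\in\Omega}$ form a basis of $K$ in any order. For $f\in K^*$ we write $f(\omega)=f(\delta_\omega)$. The dual norms are given by $\|f\|_k^*=\sup_\omega|f(\omega)|/w_k(\omega)$.

We use the following classical results, all of which are proved in \cite[Chapters 28 and 31]{MV}. Part (1) is the Grothendieck--Pietsch criterion and part (2) is the Dynin--Mityagin theorem \cite{DyM}. Parts (3) and (4) are due to Vogt \cite{V} and to Vogt and Wagner \cite{VW}.

\begin{theorem}\label{T:classical}
Let $K$ be the K\"othe space above.
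\begin{enumerate}
\item $K$ is nuclear if for each $k$ there is an $l$ with $\sum_\omega w_k(\omega)/w_l(\omega)<\infty$.
\item Suppose that $K$ is nuclear and that a closed subspace $F$ has a basis $(e_j)$. Then the coordinate functionals $(e_j^*)$ are continuous, and for each $k$ there are $l$ and $C$ such that
\[
 \sum_j|e_j^*(v)|\,\|e_j\|_k\leqslant C\|v\|_l\hspace{1cm}\textrm{ for all }v\in F.
\]
\item Suppose that $K$ is nuclear and that for each $k$ there is an $l$ with $\|v\|_k^2\leqslant\|v\|_1\|v\|_l$ for all $v\in K$. Then $K$ is isomorphic to a subspace of $s$.
\item Suppose that $K$ is nuclear and that for each $k$ there is an $l$ with $(\|f\|_l^*)^2\leqslant\|f\|_k^*\|f\|_m^*$ for all $m\in\N$ and $f\in K^*$. Then $K$ is isomorphic to a quotient of $s$.
\end{enumerate}
\end{theorem}

For $u\in\Z^d$ we put $|u|=\max_l|u_l|$. Since a symbol is real analytic, there are $C,\gamma>0$ such that
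\begin{equation}\label{E:decay}
 \|p_u\|\leqslant Ce^{-\gamma|u|}\hspace{1cm}\textrm{ for all }u\in\Z^d.
\end{equation}
If $P$ is a symbol then so is $I-P$. We next give a symbol with real coefficients for which no multiple of $V_P$ or of $V_{I-P}$ is trivial. Only the basic properties of Chern classes are needed, for which we refer to \cite{MS}.

\begin{example}\label{example}
We begin with a standard model on $\T^2$, taken from \cite{QWZ}. Let
\[
 \mu(\theta)=(\sin\theta_1,\ \sin\theta_2,\ 1-\cos\theta_1-\cos\theta_2)\in\R^3.
\]
The first two coordinates vanish at four points, where the third coordinate takes the values $-1,1,1,3$. Thus $\mu$ has no zeros. The map $\mu/\|\mu\|_2:\T^2\to S^2$ takes the value $(0,0,-1)$ only at $\theta=0$, and it is a local diffeomorphism there. It therefore has degree $\pm1$. The matrix
\[
 Q_0=\frac12I+\frac1{2\|\mu\|_2}\begin{pmatrix}\mu_3&\mu_1-i\mu_2\\ \mu_1+i\mu_2&-\mu_3\end{pmatrix}
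\]
is a rank one projection depending analytically on $\theta$. Its range is the pullback of a Hopf line bundle by $\mu/\|\mu\|_2$. Hence $c_1(V_{Q_0})$ generates $H^2(\T^2;\Z)$.

On $\T^4$ define
\[
 Q(\theta)=Q_0(\theta_1,\theta_2)\otimes Q_0(\theta_3,\theta_4)=\sum_{u\in\Z^4}e^{iu\cdot\theta}q_u .
\]
The line bundle $V_Q$ has first Chern class $c=a+b$, where $a$ and $b$ are the generators coming from the two copies of $\T^2$. So $c^2=2ab$ is a nonzero element of $H^4(\T^4;\Z)\cong\Z$. Now let
\[
 p_u=\begin{pmatrix}\operatorname{Re}q_u&-\operatorname{Im}q_u\\ \operatorname{Im}q_u&\operatorname{Re}q_u\end{pmatrix}\in M_8(\R).
\]
A single complex similarity takes every $p_u$ to $q_u\oplus\overline{q_u}$. It takes $P(\theta)=\sum e^{iu\cdot\theta}p_u$ to $Q(\theta)\oplus\overline{Q(-\theta)}$, and so $P$ is a symbol over $\R$ as well as over $\C$. The map $\theta\mapsto-\theta$ acts as the identity on $H^2(\T^4;\Z)$, and conjugation changes the sign of $c_1$. Hence $V_P$ has total Chern class $(1+c)(1-c)=1-c^2$. As $V_P\oplus V_{I-P}$ is trivial, $V_{I-P}$ has total Chern class $1+c^2$. The sums of $h$ copies of these bundles have total Chern classes $1-hc^2$ and $1+hc^2$. Neither sum is trivial for any $h\geqslant1$.
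\end{example}

\section{Constructing a nuclear associated space}\label{S:construct}

Fix $d,\nu\in\N$ and put $r=4d$. Let $\psi_1,\dots,\psi_r$ list the functions $\pm\cos\theta_l$ and $\pm\sin\theta_l$ on $\T^d$, where $1\leqslant l\leqslant d$. Define
\[
 M_1=2\qquad\textrm{and}\qquad N_n=M_{n+1}=M_n^{3r+2}.
\]
When $n$ is understood we write $M=M_n$ and $N=N_n$. The $n$th block of coordinates is
\[
 \Omega_n=\{n\}\times X_n\times\{1,\dots,\nu\},\qquad\textrm{where }X_n=(\Z/N_n\Z)^d,
\]
and $\Omega=\bigcup_n\Omega_n$. We call $x$ the \emph{position} of $\omega=(n,x,i)$. For $x\in X_n$, let $[x]\in\Z^d$ be the representative with all coordinates in $(-N/2,N/2]$, and put $\dist(x,y)=|[x-y]|$.

For $\omega=(n,x,i)$ let
\[
 \alpha_0(\omega)=M\qquad\textrm{and}\qquad\alpha_b(\omega)=M^{3b+\psi_b(2\pi x/N)}\quad\textrm{for }1\leqslant b\leqslant r.
\]
These functions do not depend on $i$, and on $\Omega_n$ they satisfy
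\begin{equation}\label{E:alpha}
 M=\alpha_0<M^2\leqslant\alpha_1\leqslant\dots\leqslant\alpha_r\leqslant N/M.
\end{equation}

Assign to each $n$ a tuple of integers $1<k^n_1<\dots<k^n_r$, in such a way that every such tuple is assigned to infinitely many $n$. Put $k_0^n=1$ and $k_{r+1}^n=\infty$. For $k\in\N$, let $b(n,k)$ be the index $b\in\{0,\dots,r\}$ with $k^n_b\leqslant k<k^n_{b+1}$.

\begin{definition}\label{D:K}
The space $K$ of \emph{type I} is the K\"othe space on $\Omega$ with weights
\[
 w_k=\exp(k\beta_k),\qquad\textrm{where }\beta_k=\alpha_{b(n,k)}\textrm{ on }\Omega_n.
\]
The space $K$ of \emph{type II} is the K\"othe space on $\Omega$ with weights
\[
 w_k=\exp(-\beta_k/k),\qquad\textrm{where }\beta_k=\alpha_{r-b(n,k)}\textrm{ on }\Omega_n.
\]
\end{definition}

By \eqref{E:alpha}, $\beta_k$ is nondecreasing in $k$ for type I and nonincreasing in $k$ for type II. For both types we therefore have, on $\Omega_n$,
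\begin{equation}\label{E:weights}
 \frac{w_k}{w_{k+1}}\leqslant\exp\Big(-\frac{M}{k(k+1)}\Big)\qquad\textrm{and}\qquad|\log w_k|\leqslant\frac{kN}{M}.
\end{equation}

\begin{proposition}\label{P:nuclear}
Both spaces are nuclear. The space of type I is isomorphic to a subspace of $s$, and the space of type II is isomorphic to a quotient of $s$.
\end{proposition}

\begin{proof}
The cardinality $\nu N_n^d$ of $\Omega_n$ is a fixed polynomial in $M_n$. Hence \eqref{E:weights} gives $\sum_\omega w_k(\omega)/w_{k+1}(\omega)<\infty$, and $K$ is nuclear by Theorem \ref{T:classical}(1).

For type I we have $w_k^2\leqslant w_{2k}\leqslant w_1w_{2k}$. By the Cauchy--Schwarz inequality, Theorem \ref{T:classical}(3) applies with $l=2k$. For type II we have $w_{2k}^2\geqslant w_k\geqslant w_kw_m$ for all $m$, so Theorem \ref{T:classical}(4) applies with $l=2k$.
\end{proof}

We regard $v\in K$ as a family of vectors $v(n,x)\in\F^\nu$, and we write $w_k(n,x)$ for the common value of $w_k(n,x,i)$. Given a symbol $P$, define
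\begin{equation}\label{E:Pi}
 (\Pi_Pv)(n,x)=\sum_{u\in\Z^d}p_u\,v(n,x-u).
\end{equation}

\begin{proposition}\label{P:proj}
For either type, $\Pi_P$ is a continuous projection on $K$, and $\Pi_{I-P}=I-\Pi_P$.
\end{proposition}

\begin{proof}
The identity $P(\theta)^2=P(\theta)$ says that $\sum_{u'}p_{u'}p_{u-u'}=p_u$. So $\Pi_P$ is idempotent on each block. The formula for $\Pi_{I-P}$ is immediate.

To prove continuity, fix $k$ and let $\gamma$ be as in \eqref{E:decay}. We claim that there is a constant $C_k$ such that
\begin{equation}\label{E:shift}
 w_k(n,x+u)\leqslant C_ke^{\gamma|u|/2}w_{2k}(n,x)\hspace{1cm}\textrm{ for all }n,x,u.
\end{equation}
Each block is finite, so we need only consider large $n$.

Suppose first that $|u|\leqslant N/\sqrt M$. Replacing $x$ by $x+u$ changes each $\psi_b(2\pi x/N)$ by at most $2\pi/\sqrt M$. For large $n$ we have $M^{2\pi/\sqrt M}\leqslant2$, and so
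\[
 \tfrac12\beta_k(n,x)\leqslant\beta_k(n,x+u)\leqslant2\beta_k(n,x).
\]
For type I this gives $w_k(n,x+u)\leqslant\exp(2k\beta_k(n,x))\leqslant w_{2k}(n,x)$. For type II it gives $w_k(n,x+u)\leqslant\exp(-\beta_k(n,x)/2k)\leqslant w_{2k}(n,x)$.

Now suppose that $|u|>N/\sqrt M$. By \eqref{E:weights}, for large $n$,
\[
 \log\frac{w_k(n,x+u)}{w_{2k}(n,x)}\leqslant\frac{3kN}{M}\leqslant\frac{3k|u|}{\sqrt M}\leqslant\frac{\gamma|u|}2.
\]
This proves \eqref{E:shift}. Combining it with \eqref{E:decay} and \eqref{E:Pi}, we obtain a constant $C_k'$ with
\[
 \|\Pi_Pv\|_k\leqslant C_k'\sum_{u\in\Z^d}e^{-\gamma|u|/2}\,\|v\|_{2k}.\qedhere
\]
\end{proof}

\begin{remark}\label{R:frame}
Each $v\in\Pi_P(K)$ has the absolutely convergent expansion $v=\sum_\omega v(\omega)\Pi_P\delta_\omega$. Thus the vectors $\Pi_P\delta_\omega$ and the coordinate functionals form a Schauder frame for $\Pi_P(K)$, with nuclear associated space $K$. The analysis operator is the inclusion and the synthesis operator is $\Pi_P$.
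\end{remark}

\section{Localizing a basis}\label{S:local}

Let $K$ be of either type. We shall work along an infinite set $\mathcal N\subseteq\N$ of blocks. A quantity depending on $n\in\mathcal N$, and possibly on further parameters, is called \emph{moderate} if its absolute value is at most $e^{CM_n}$. It is called \emph{negligible} if its absolute value is at most $e^{-M_n^2/C}$. In both cases the estimate is required for all large $n\in\mathcal N$, uniformly in the parameters, with $C$ independent of $n$.

Fixed powers of $N_n$ are moderate. A moderate quantity times a negligible one is negligible, and so is a sum of moderately many negligible terms. We also put
\[
 \rho(\omega)=\frac1{\nu N_n^{d+1}}\quad\textrm{for }\omega\in\Omega_n,\qquad\textrm{so that}\quad\sum_{\omega\in\Omega}\rho(\omega)=\sum_n\frac1{N_n}<1.
\]

The next lemma contains all that we use about the weights. It says that on suitable blocks a continuous matrix essentially connects only nearby positions, and that a round trip through any other block contributes almost nothing.

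\begin{lemma}\label{L:matrix}
Let $W:\Omega\times\Omega\to[0,\infty)$. Suppose that for each $k\in\N$ there are $\sigma(k)\geqslant k$ and $C_k$ such that
\begin{equation}\label{E:W}
 W(\omega,\omega')\leqslant C_k\frac{w_{\sigma(k)}(\omega')}{w_k(\omega)}\hspace{1cm}\textrm{ for all }\omega,\omega'\in\Omega.
\end{equation}
Then there is an infinite set $\mathcal N\subseteq\N$ such that the following hold for $n\in\mathcal N$ and $\omega,\omega'\in\Omega_n$.
\begin{enumerate}
\item[(i)] $W(\omega,\omega')$ is moderate.
\item[(ii)] $W(\omega,\omega')$ is negligible if the positions of $\omega$ and $\omega'$ are at distance at least $N/4$.
\item[(iii)] $\displaystyle\sum_{\omega''\notin\Omega_n}\frac{W(\omega,\omega'')W(\omega'',\omega')}{\rho(\omega'')}$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $k_0=1$ and $k_{b+1}=\sigma(k_b)+1$ for $0\leqslant b<r$. Let $\mathcal N$ be the set of those $n$ to which the tuple $(k_1,\dots,k_r)$ was assigned. Then
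\begin{equation}\label{E:range}
 b(n,k_b)=b(n,\sigma(k_b))=b\hspace{1cm}\textrm{ for }n\in\mathcal N\textrm{ and }0\leqslant b\leqslant r.
\end{equation}

We treat the two types together. For type I, put $W^\sharp=W$. Taking $k=k_b$ in \eqref{E:W} gives
\[
 W^\sharp(\omega,\omega')\leqslant C_k\exp\big(\sigma(k)\beta_{\sigma(k)}(\omega')-k\beta_k(\omega)\big).
\]
For type II, put $W^\sharp(\omega,\omega')=W(\omega',\omega)$. Taking $k=k_{r-b}$ in \eqref{E:W} gives
\[
 W^\sharp(\omega,\omega')\leqslant C_k\exp\big(\beta_k(\omega')/k-\beta_{\sigma(k)}(\omega)/\sigma(k)\big).
\]
So in both cases there are a constant $C\geqslant1$ and positive functions $A_b,B_b$ on $\Omega$, for $0\leqslant b\leqslant r$, such that
\begin{equation}\label{E:key}
 W^\sharp(\omega,\omega')\leqslant C\exp\big(CA_b(\omega')-B_b(\omega)/C\big)\hspace{.6cm}\textrm{ for all }\omega,\omega'\in\Omega.
\end{equation}
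Let $n\in\mathcal N$. By \eqref{E:range} we have $A_b=B_b=\alpha_b$ on $\Omega_n$. By \eqref{E:alpha} we have $A_b\leqslant N_m\leqslant M_n$ on $\Omega_m$ whenever $m<n$. Note also that each of the three assertions holds for $W$ if and only if it holds for its transpose.

Taking $b=0$ in \eqref{E:key} shows that
\begin{equation}\label{E:moderate}
 W^\sharp(\omega,\omega')\leqslant Ce^{CM}\hspace{1cm}\textrm{ for all }\omega\in\Omega\textrm{ and }\omega'\in\Omega_n.
\end{equation}
In particular, (i) holds.

For (ii), let $x$ and $x'$ be the positions of $\omega$ and $\omega'$. There is a coordinate $l$ with $|e^{2\pi ix_l/N}-e^{2\pi ix'_l/N}|\geqslant\sqrt2$. Either the real parts or the imaginary parts of these two numbers differ by at least $1$. Hence $\psi_b(2\pi x/N)-\psi_b(2\pi x'/N)\geqslant1$ for some $1\leqslant b\leqslant r$, which means that $\alpha_b(\omega)\geqslant M\alpha_b(\omega')$. For large $n$, \eqref{E:key} and \eqref{E:alpha} now give
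\[
 W^\sharp(\omega,\omega')\leqslant C\exp\Big(-\alpha_b(\omega)\Big(\frac1C-\frac CM\Big)\Big)\leqslant Ce^{-M^2/2C}.
\]

For (iii), we first consider $\omega''\in\Omega_m$ with $m<n$. Taking $b=1$ in \eqref{E:key} gives
\[
 W^\sharp(\omega,\omega'')\leqslant C\exp(CM-M^2/C),
\]
which is negligible. By \eqref{E:moderate}, $W^\sharp(\omega'',\omega')$ is moderate. The number of such $\omega''$ and the numbers $1/\rho(\omega'')$ are moderate as well. So the earlier blocks make a negligible contribution to (iii).

Next let $\omega''\in\Omega_m$ with $m>n$, and put $k=\sigma(1)+1$. Apply \eqref{E:W} with the index $1$ to the first factor and with the index $k$ to the second. By \eqref{E:weights},
\begin{align*}
 W(\omega,\omega'')W(\omega'',\omega')&\leqslant C_1C_k\,\frac{w_{k-1}(\omega'')}{w_k(\omega'')}\cdot\frac{w_{\sigma(k)}(\omega')}{w_1(\omega)}\\
 &\leqslant C_1C_k\exp\Big(-\frac{M_m}{k^2}+(\sigma(k)+1)\frac NM\Big).
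\end{align*}
The sum of $1/\rho$ over $\Omega_m$ is a fixed polynomial in $M_m$, and $M_m\geqslant M_{n+1}=N$. Thus the total contribution of the later blocks is at most a constant times
\[
 \exp\Big(-\frac{N}{2k^2}+(\sigma(k)+1)\frac NM\Big).
\]
This is negligible because $N\geqslant M^2$ and $M\to\infty$.
\end{proof}

Consider matrices, one for each $n\in\mathcal N$, in which every row and every column has been given a position in $X_n$. We call such a matrix \emph{local} if the following conditions hold.
\begin{enumerate}
\item[(a)] The numbers of rows and of columns are moderate.
\item[(b)] All entries are moderate.
\item[(c)] An entry is negligible whenever the positions of its row and its column are at distance at least $N/4$.
\end{enumerate}
Let $\Pi_n$ denote the $\Omega_n\times\Omega_n$ matrix of $\Pi_P$ on the $n$th block.

\begin{proposition}\label{P:local}
Suppose that $\Pi_P(K)$ has a basis. Then there is an infinite set $\mathcal N\subseteq\N$ with the following property. For each $n\in\mathcal N$ there are a finite set $J_n$ whose elements have positions in $X_n$, a local $\Omega_n\times J_n$ matrix $E$, and a local $J_n\times\Omega_n$ matrix $D$, such that all entries of
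\[
 DE-I\qquad\textrm{and}\qquad ED-\Pi_n
\]
are negligible.
\end{proposition}

\begin{proof}
Let $(e_j)$ be a basis of $\Pi_P(K)$ and put $f_j=e_j^*\circ\Pi_P\in K^*$. Expanding $e_l$ in the unit vectors, and $\Pi_P\delta_{\omega'}$ in the basis $(e_j)$, we get
\begin{equation}\label{E:biorth}
 \sum_{\omega\in\Omega}f_j(\omega)e_l(\omega)=\delta_{jl}\qquad\textrm{and}\qquad\sum_je_j(\omega)f_j(\omega')=(\Pi_P\delta_{\omega'})(\omega).
\end{equation}
Define
\[
 W(\omega,\omega')=\sum_j|e_j(\omega)|\,|f_j(\omega')|.
\]
By Theorem \ref{T:classical}(2) and the continuity of $\Pi_P$, for each $k$ there are $\sigma(k)\geqslant k$ and $C_k$ such that
\[
 w_k(\omega)W(\omega,\omega')\leqslant\sum_j|f_j(\delta_{\omega'})|\,\|e_j\|_k\leqslant C_k\|\delta_{\omega'}\|_{\sigma(k)}=C_kw_{\sigma(k)}(\omega').
\]
Thus Lemma \ref{L:matrix} applies to $W$. Let $\mathcal N$ be the set which it provides.

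We now attach each basis vector to one coordinate. Since $\sum_\omega f_j(\omega)e_j(\omega)=1$ and $\sum_\omega\rho(\omega)<1$, there is $\omega_j\in\Omega$ with $|f_j(\omega_j)e_j(\omega_j)|\geqslant\rho(\omega_j)$. Multiplying $e_j$ by a nonzero scalar and dividing $f_j$ by the same scalar changes neither $W$ nor \eqref{E:biorth}. So we may assume that
\[
 e_j(\omega_j)=1\qquad\textrm{and}\qquad|f_j(\omega_j)|\geqslant\rho(\omega_j).
\]
The definition of $W$ then gives, for all $\omega,\omega'\in\Omega$,
\begin{equation}\label{E:anchor}
 |e_j(\omega)|\leqslant\frac{W(\omega,\omega_j)}{\rho(\omega_j)}\qquad\textrm{and}\qquad\sum_{j:\,\omega_j=\omega}|f_j(\omega')|\leqslant W(\omega,\omega').
\end{equation}
Taking $\omega'=\omega$ in the second inequality, we see that
\begin{equation}\label{E:count}
 \#\{j:\omega_j=\omega\}\leqslant W(\omega,\omega)/\rho(\omega).
\end{equation}

For $n\in\mathcal N$ let $J_n=\{j:\omega_j\in\Omega_n\}$, and give $j\in J_n$ the position of $\omega_j$. For $\omega\in\Omega_n$ and $j\in J_n$ put
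\[
 E(\omega,j)=e_j(\omega)\qquad\textrm{and}\qquad D(j,\omega)=f_j(\omega).
\]
By \eqref{E:count} and Lemma \ref{L:matrix}(i), the cardinality of $J_n$ is moderate. By \eqref{E:anchor} and Lemma \ref{L:matrix}(i) and (ii), both $E$ and $D$ are local.

For $j,l\in J_n$, the first identity in \eqref{E:biorth} and \eqref{E:anchor} give
\[
 |(DE)(j,l)-\delta_{jl}|\leqslant\sum_{\omega''\notin\Omega_n}|f_j(\omega'')e_l(\omega'')|\leqslant\frac1{\rho(\omega_l)}\sum_{\omega''\notin\Omega_n}W(\omega_j,\omega'')W(\omega'',\omega_l).
\]
For $\omega,\omega'\in\Omega_n$, the second identity in \eqref{E:biorth} and \eqref{E:anchor} give
\begin{align*}
 |(ED-\Pi_n)(\omega,\omega')|&\leqslant\sum_{\omega''\notin\Omega_n}\ \sum_{j:\,\omega_j=\omega''}|e_j(\omega)|\,|f_j(\omega')|\\
 &\leqslant\sum_{\omega''\notin\Omega_n}\frac{W(\omega,\omega'')W(\omega'',\omega')}{\rho(\omega'')}.
\end{align*}
Since $\rho\leqslant1$ and $1/\rho(\omega_l)$ is moderate, both bounds are negligible by Lemma \ref{L:matrix}(iii).
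\end{proof}

\section{Bases and trivial bundles}\label{S:bundle}

From now on all matrices act on complex vectors, whichever field $\F$ is. Let $A$ be a matrix whose rows and columns have positions in $X_n$. For $\theta\in\T^d$, the \emph{twist} $A^\theta$ is obtained by multiplying each entry of $A$ by $e^{i\theta\cdot[x-y]}$, where $x$ is the position of its row and $y$ is the position of its column. Twisting is linear, it preserves the absolute values of the entries, and it fixes the identity matrix. As $[x-y]\in\Z^d$, the map $\theta\mapsto A^\theta$ is well defined and continuous on $\T^d$.

\begin{lemma}\label{L:twist}
Let $A$ and $B$ be local matrices such that the columns of $A$ and the rows of $B$ have the same index set and the same positions. Then the entries of $A^\theta B^\theta-(AB)^\theta$ are negligible, uniformly in $\theta$.
\end{lemma}

\begin{proof}
An entry of the difference is a sum of moderately many terms of the form
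\[
 \big(e^{i\theta\cdot([x-y]+[y-z])}-e^{i\theta\cdot[x-z]}\big)\,ab.
\]
Here $a$ is an entry of $A$ with positions $x,y$, and $b$ is an entry of $B$ with positions $y,z$. If $\dist(x,y)<N/4$ and $\dist(y,z)<N/4$, then $[x-y]+[y-z]=[x-z]$ and the term vanishes. Otherwise one of $a,b$ is negligible and the other is moderate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that $\Pi_P(K)$ has a basis, and let $\mathcal N$, $J_n$, $E$, and $D$ be given by Proposition \ref{P:local}. For $n\in\mathcal N$ and $\theta\in\T^d$, define an operator $R_\theta$ on the functions $v:X_n\to\C^\nu$ by
\[
 (R_\theta v)(x)=\sum_{u\in\Z^d}e^{i\theta\cdot u}p_u\,v(x-u).
\]

We first identify the range of $R_\theta$. Let $\Xi=(2\pi/N)\Z^d/2\pi\Z^d$, a subgroup of $\T^d$ with $N^d$ elements. If $\xi\in\Xi$ and $v(x)=e^{-i\xi\cdot x}v_0$, then
\[
 (R_\theta v)(x)=e^{-i\xi\cdot x}P(\theta+\xi)v_0.
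\]
So the discrete Fourier transform, which does not depend on $\theta$, conjugates $R_\theta$ to $\bigoplus_{\xi\in\Xi}P(\theta+\xi)$. In particular $R_\theta$ is an idempotent, and its ranges form a vector bundle $V$ over $\T^d$. This bundle is the direct sum of the pullbacks of $V_P$ by the translations $\theta\mapsto\theta+\xi$. Each translation is homotopic to the identity. Therefore
\begin{equation}\label{E:bundle}
 V\textrm{ is isomorphic to the direct sum of }N^d\textrm{ copies of }V_P.
\end{equation}

We next compare $R_\theta$ with the twist of $\Pi_n$. The $\nu\times\nu$ block of $R_\theta-\Pi_n^\theta$ at the positions $x,y$ is
\[
 \sum_{u\equiv x-y\ (\mathrm{mod}\ N)}\big(e^{i\theta\cdot u}-e^{i\theta\cdot[x-y]}\big)p_u.
\]
The term with $u=[x-y]$ vanishes, and all the other terms have $|u|\geqslant N/2$. By \eqref{E:decay}, and since $N\geqslant M^2$, the sum is negligible.

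A matrix of moderate size with negligible entries has negligible operator norm for the Euclidean norms. Hence Proposition \ref{P:local} and Lemma \ref{L:twist} show that
\begin{equation}\label{E:approx}
 \sup_{\theta}\|D^\theta E^\theta-I\|\qquad\textrm{and}\qquad\sup_\theta\|E^\theta D^\theta-R_\theta\|
\end{equation}
are negligible. The norms of $D^\theta$, $E^\theta$, and $R_\theta$ are moderate, uniformly in $\theta$.

Consider the map
\[
 T_\theta=R_\theta E^\theta:\C^{J_n}\to R_\theta(\C^{\Omega_n}),
\]
which depends continuously on $\theta\in\T^d$. We have
\begin{align*}
 D^\theta T_\theta-I&=D^\theta(R_\theta-E^\theta D^\theta)E^\theta+\big((D^\theta E^\theta)^2-I\big),\\
 T_\theta D^\theta R_\theta-R_\theta&=R_\theta(E^\theta D^\theta-R_\theta)R_\theta.
\end{align*}
By \eqref{E:approx}, both right hand sides have negligible norm. Fix $n\in\mathcal N$ so large that both norms are less than $1$ for every $\theta$. The first identity shows that $T_\theta$ is injective. The second shows that $T_\theta D^\theta$ restricts to an invertible operator on the range of $R_\theta$, and so $T_\theta$ maps onto that range.

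Thus $(T_\theta)_{\theta\in\T^d}$ is a trivialization of $V$. By \eqref{E:bundle}, the theorem holds with $h=N^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
Let $P$ be the symbol of Example \ref{example}, so that $d=4$ and $\nu=8$. Let $K$ be the space of type I or of type II over $\F$. It has a basis, and by Proposition \ref{P:nuclear} it is nuclear and isomorphic to a subspace of $s$ or to a quotient of $s$, respectively. By Proposition \ref{P:proj},
\[
 K=F\oplus G,\qquad\textrm{where }F=\Pi_P(K)\textrm{ and }G=\Pi_{I-P}(K).
\]
No positive multiple of $V_P$ or of $V_{I-P}$ is trivial. So Theorem \ref{T:main} shows that neither $F$ nor $G$ has a basis.

Finally, let $m\in\N$. The weights in Definition \ref{D:K} do not depend on $\nu$. Hence the space constructed with $m\nu$ in place of $\nu$ is $K^m$, and the direct sum of $m$ copies of the symbol $P$ projects it onto $F^m$. The bundle of this symbol is the sum of $m$ copies of $V_P$, which again has no trivial positive multiple. By Theorem \ref{T:main}, $F^m$ has no basis. The same argument applies to $G^m$.
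\end{proof}

\begin{remark}
Over $\C$ one may use the symbol $Q_0$ of Example \ref{example}, with $d=\nu=2$. The four dimensional torus is used only to obtain real coefficients. In every case $\Pi_P(K)$ has an absolute finite dimensional decomposition, given by the blocks. By Remark \ref{R:frame}, it also has an absolutely convergent Schauder frame.
\end{remark}

\end{document}
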